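# Planar Graph Homomorphisms with Complex Weights Are #P-Hard or Low for PP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the planar partition function of every symmetric matrix with algebraic complex entries, over every domain size. Either the problem is #P-hard, or on each component of the matrix the partition function is a product of explicit local factors, Ising partition functions, and a Hadamard core whose nonzero values lie in a finitely generated group. In the second case the FKT algorithm computes the Ising factors, and an oracle in LWPP, a class that is low for PP, computes the core. The two cases are exclusive unless the counting hierarchy collapses. Earlier classifications for all domain sizes required nonnegative entries.

## 1 Introduction

In the 1960s Kasteleyn, Temperley and Fisher found how to count the perfect matchings of a planar graph with a Pfaffian [Ka, TF]. Their FKT algorithm evaluates the zero-field Ising model on every planar graph, although the same problem is #P-hard on general graphs. Valiant's holographic algorithms [Va] carried it to many problems that do not look like matchings. What else can planarity provide? For counting constraint satisfaction over Boolean variables, Cai and Fu [CF] proved that it provides nothing else.

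Beyond the Boolean domain the basic test case is graph homomorphisms. A symmetric $q\times q$ matrix $M$ defines the partition function
$$Z_M(G)=\sum_{x:V(G)\to[q]}\ \prod_{uv\in E(G)}M(x_u,x_v),$$
and Pl-GH$(M)$ is the problem of computing it on planar graphs. On general graphs the classification went from 0-1 matrices [DG] and nonnegative matrices [BG] to real [GGJT] and complex ones [CCL]. The last two steps were especially difficult, because cancellation creates new tractable problems built on Hadamard matrices. We take these two steps in the plane.

**Theorem 1.1.** *For every symmetric matrix $M$ of algebraic complex numbers, one of the following holds.*

1. *Pl-GH$(M)$ is #P-hard.*
2. *On each component of $M$, the partition function factors into explicit local terms, Ising partition functions, and a Hadamard core whose nonzero planar values lie in a finitely generated multiplicative group. Then Pl-GH$(M)\in\mathrm{FP}^{\mathrm{LWPP}}$.*

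*No matrix satisfies both unless $\mathrm{PP}^{\mathrm{PP}}=\mathrm{PP}$.*

The exact criterion is Definition 2.1. When the values are rational, the condition on the core says that only finitely many primes ever divide them. Thus, apart from local terms, the Ising model is the only way for a problem that is not #P-hard to take arithmetically unrestricted values.

There are three groups of predecessors.

(I) The Boolean case is due to Guo and Williams [GW], and is contained in [CF].

(II) Cai and Maran classified real $3\times3$ matrices and nonnegative $4\times4$ matrices of full rank [CM1, CM2]. Cai, Maran and Young [CMY] treated nonnegative matrices whose colors can be separated by gadgets, and identified quantum automorphisms as the obstacle to that method. Maran, Cai and Tang [MCT] gave spectral hardness criteria.

(III) Liu and Meng [LM] and, independently, Cai and Tang [CT] classified all nonnegative matrices. We use their theorem as a black box. It does not address Hadamard matrices, whose entries all have the same modulus.

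We do not prove that the oracle in case 2 can be removed, nor that the criterion is decidable. The oracle is used only for the core. Its class LWPP [FFK] also contains graph isomorphism [KST].

The cores include more than the Gauss sums of [CCL]. Let $H$ be a real Hadamard matrix of order 12, and take the bipartite matrix with block $H\otimes\left[\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right]$. Its partition function vanishes unless the input is bipartite and Eulerian. A planar graph of that kind with an edge has two parallel edges or a vertex of degree two, and either can be eliminated. So the planar problem is in FP, while the general one is #P-hard [GGJT]. This behavior of Hadamard matrices in the plane is the one found by Chan and Martin [ChM] and Gromada [Gr].

The main new step is a cabling argument. A gadget made from a Hadamard matrix is a diagram of crossing strands, and any strand can be replaced by three parallel copies. If the gadget realizes a nontrivial Ising interaction, then its cable realizes a signature of arity 4 that matchgates cannot express. The theorem of Cai and Fu then gives hardness. Section 2.5 gives a fuller outline.

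## 2 Preliminaries

### 2.1 Problems and Definitions

All constants are algebraic, reductions are polynomial-time Turing reductions, and graphs may have loops and parallel edges. We write $\mathfrak i=\sqrt{-1}$. The entrywise product is $A\circ B$, and $\bar A$ and $|A|$ are also taken entrywise.

A *Hadamard matrix* is a square matrix of roots of unity with orthogonal rows. Two rows, or two columns, are *twins* if they are proportional. On $\{\pm1\}$, the Ising matrix $K_t$ has diagonal entries $1$ and off-diagonal entries $t$. A *character* of the cube $\{\pm1\}^k$ is a product of distinct coordinates. A function has *degree $j$* if it is a combination of characters with exactly $j$ factors. A set of numbers is *smooth* if its nonzero members lie in a finitely generated multiplicative group.

A *component* of $M$ is a connected component of its support graph that has at least one edge or loop. We write it as $(U,V)$, where $U,V$ are its two sides if it is bipartite, and $U=V$ is the whole component otherwise. We call $U$ and $V$ *sorts*. A *sorting* of a connected graph assigns sorts to its vertices so that every edge joins $U$ to $V$. There are at most two sortings. For a connected graph with an edge, $Z_M$ is a sum over components and sortings.

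**Definition 2.1.** A component $(U,V)$ has *smooth Ising form* if the following hold.

**(F1)** There are a Hadamard matrix $H$, symmetric if $U=V$, and nonzero numbers $t_1,\dots,t_k$. Each color $x$ has a nonzero number $\lambda(x)$, a point $s(x)\in\{\pm1\}^k$ and an index $a(x)$, such that on $U\times V$
$$M(x,y)=\lambda(x)\lambda(y)\,H(a(x),a(y))\prod_{j=1}^kK_{t_j}(s_j(x),s_j(y)).$$

**(F2)** For each sort and each $d\ge1$, the sum of $\lambda(x)^d$ over the colors of that sort with $s(x)=\sigma$ and $a(x)=\alpha$ equals $c_d\,\chi_d(\sigma)\,O_d(\alpha)$. Here $\chi_d$ is a character, and every entry of $O_d$ is zero or a root of unity. We normalize the first nonzero entry of $O_d$ to be $1$, and suppress the dependence on the sort.

**(F3)** The values of the *core*
$$Z_{\rm core}(G)=\sum_a\ \prod_vO_{\deg v}(a_v)\prod_{uv}H(a_u,a_v)$$
on connected sorted planar graphs form a smooth set.

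The entries of all $O_d$ lie in one number field, so only finitely many vectors $O_d$ occur.

### 2.2 Some Known Results

**Theorem 2.2** ([LM, Theorem 1.1]; see also [CT]). *For a symmetric nonnegative matrix $A$, Pl-GH$(A)$ is #P-hard unless every component is, after a permutation,*
$$(uu^T)\otimes K_{t_1}\otimes\dots\otimes K_{t_k}\qquad\text{or}\qquad\begin{bmatrix}0&uv^T\\ vu^T&0\end{bmatrix}\otimes K_{t_1}\otimes\dots\otimes K_{t_k},$$
*with $u$, $v$ and all $t_j$ positive.*

**Theorem 2.3** ([CF]). *Planar Boolean #CSP$(\mathcal F)$ is #P-hard unless $\mathcal F$ is contained in the affine signatures, the product-type signatures, or the set $\widehat{\mathscr M}$ of Hadamard transforms of matchgate signatures. In these cases it is in FP.*

We need a few facts from [CF]. For $0<t<1$, the matrix $K_t$ is neither affine nor of product type. The set $\widehat{\mathscr M}$ is closed under planar gadgets, and contains all $K_t$ and the unary signature $[1,-1]$. The matchgate identity
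$$f_{0000}f_{1111}-f_{1100}f_{0011}+f_{1010}f_{0101}-f_{1001}f_{0110}=0$$
fails for the Hadamard transforms of the even parity function of arity 4 and of the crossover function. So neither of these two functions is in $\widehat{\mathscr M}$.

A language is in LWPP if some GapP function equals $h(1^n)$ on its members of length $n$ and is zero elsewhere, where $h\in\mathrm{FP}$ is nowhere zero. GapP is closed under products of polynomially many factors, and $\mathrm{PP}^{\mathrm{LWPP}}=\mathrm{PP}$ [FFK, KST].

### 2.3 Realization and Interpolation

A *signature* is a function of variables that range over sorts. A planar instance is a plane bipartite graph of variables and signatures, in which the arguments of each signature appear in cyclic order. A *gadget* also has terminal variables on the outer face, which are not summed. We treat binary signatures as matrices, unary signatures as diagonal matrices, and relations as 0-1 matrices.

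A *clone* is a set $\mathcal L$ of signatures with three closure properties.

- **(R1)** It is closed under planar gadgets and scalar multiples.
- **(R2)** If $A_1,\dots,A_r\in\mathcal L$ are matrices of one shape, it contains the algebraic points in the Zariski closure of $\{cA_1^{\circ n_1}\circ\dots\circ A_r^{\circ n_r}:c\in\mathbb C,\ n_j\ge1\}$.
- **(R3)** If $A\in\mathcal L$ is positive semidefinite, it contains the algebraic points in the Zariski closure of $\{cA^n:c\in\mathbb C,\ n\ge1\}$.

A clone is *tame* if no finite subset has a #P-hard planar problem.

**Lemma 2.4.** *If the planar problem of a finite set is not #P-hard, then the clone it generates is tame.*

*Proof.* Each rule gives a reduction. This is clear for (R1). For (R2), an instance with $m$ copies of the new matrix is a form of degree $m$ in its entries, with polynomially many monomials. Monomials that agree at each of $A_1,\dots,A_r$ agree on the whole closure, so we merge them. Substituting parallel edges, with $(n_1,\dots,n_r)$ in a polynomial-size grid, determines the merged coefficients by a Vandermonde system in each index. For (R3), use paths and monomials in the eigenvalues. ∎

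From $A$, rule (R2) yields every matrix with the same support whose entries satisfy the multiplicative relations among the entries of $A$. Examples are $\bar A$, $|A|$, the support of $A$, and its entrywise inverse. Another is $\nu(A)$, where $\nu$ is any homomorphism from the group generated by the nonzero entries to the positive algebraic numbers. A number is a root of unity exactly when every such $\nu$ sends it to $1$.

Apply Theorem 2.2 to $\left[\begin{smallmatrix}0&A\\A^T&0\end{smallmatrix}\right]$, and absorb factors $K_1$ into $u$ and $v$. This gives the following.

**Corollary 2.5.** *A nonnegative matrix $A$ in a tame clone is supported on disjoint rectangles, called blocks. After permuting rows and columns, each block is $(uv^T)\otimes K_{t_1}\otimes\dots\otimes K_{t_k}$, with $u,v,t_j$ positive and $t_j\ne1$.*

The next lemma is a complex version of the one-root restriction in [LM].

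**Lemma 2.6.** *Fix a finite set of signatures. The value of a connected planar instance with one variable pinned can be computed with an oracle for instances without pins.*

*Proof.* Gluing instances at a root multiplies their unary signatures pointwise. These signatures therefore span an algebra of functions, which is spanned by the indicators of a partition. Each rooted signature $u$ is constant on the parts. Write the indicator of the part $P\ni x$ as a fixed combination of rooted signatures. Gluing those instances to the input gives $|P|\,u(x)$. ∎

In particular, if Pl-GH$(M)$ is not #P-hard, then each component of $M$, viewed as a $U\times V$ matrix, generates a tame clone.

### 2.4 Layers

We now put the Ising factors of different matrices into common coordinates. The use of a vector space of entrywise logarithms comes from [CT].

Let $\mathcal L$ be tame. Let $E\in\mathcal L$ be either $U\times V$ or an equivalence relation on one sort. If $U=V$, we regard $U\times V$ as an equivalence relation. Let $\mathcal T_E\subseteq(\mathbb C^*)^E$ be the Zariski closure of the group generated, under $\circ$, by the nonnegative members of $\mathcal L$ with support $E$.

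**Lemma 2.7.** *Each block of $E$ has $\pm1$-valued functions $s_1,\dots,s_k$ on its rows and columns, called layers. If $E$ is an equivalence relation, they are the same functions on rows and columns. The layers of all blocks are partitioned into types so that the following hold.*

*(a) Every algebraic point of $\mathcal T_E$ is in $\mathcal L$ and has the form $u(x)v(y)\prod_jK_{t_j}(s_j(x),s_j(y))$. Here $u,v\in\mathcal L$, and $t_j$ depends only on the type of $j$. Conversely, every product $\prod_jK_{t_j}$ of this kind is in $\mathcal L$, and is in $\mathcal T_E$ if no $t_j$ is zero.*

*(b) For each positive unary $w\in\mathcal L$, the $2^k$ fibers of $s$ in a block have equal $w$-mass.*

*(c) Every $A\in\mathcal L$ with support $E$ is $\Phi\circ T$, where $T\in\mathcal T_E$ and $\Phi\in\mathcal L$ has roots of unity on $E$. If $A$ is symmetric, so is $\Phi$.*

*(d) Consider a family of matrices supported in $E$, regularly parametrized by an affine space or a torus, whose members at algebraic parameters lie in $\mathcal L$. Those with support $E$ lie in one coset of $\mathcal T_E$.*

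*Proof.* A group of positive points has connected closure, so $\mathcal T_E$ is a torus. By dimension it is the closure of a finitely generated subgroup. Hence its algebraic points are in $\mathcal L$.

The entrywise logarithms of its positive points form a real vector space. By Corollary 2.5 and density, each has on every block the form
$$p(x)+q(y)+\sum_jc_js_j(x)s_j'(y),$$
where $s,s'$ are maps onto a cube with fibers of equal size. There are finitely many choices of $s,s'$, and a real vector space is not a finite union of proper subspaces. So one choice serves for all points. Discard the layers on which $c_j$ is always zero.

Take a generic positive point $A$. All its $c_j$ are nonzero, so the fibers are its twin classes. Centering rows and columns shows that $e^p$ and $e^q$ are proportional to the rank-one factors in Corollary 2.5. They therefore have equal mass on all fibers. Dividing $A$ by its row sums and column sums leaves a matrix $A'\in\mathcal L$ that is, on each block, a multiple of $\exp\sum_jc_js_js_j'$. The same reasoning applied to $\operatorname{diag}(w)A'$, and on the column side, proves (b).

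If $E$ is an equivalence relation, then $A'A'^T\in\mathcal T_E$. Its centered logarithm is $\sum_jc_j''s_j(x)s_j(y)$ with all $c_j''>0$. Hence $s_j'=\pm s_j$, and we take $s'=s$. Dividing by the diagonal removes the constants on the blocks.

The matrix $(A'A'^T)^nA'$ has coefficients $\operatorname{artanh}(\tanh^{2n+1}c_j)$. For distinct values of $|c_j|$ these sequences in $n$ are linearly independent. So the space of coefficient vectors contains the signed indicator of each level set of $|c|$.

We may take the generic vector $c$ positive. If $U\ne V$ and $E=U\times V$, change the signs of some $s_j'$. Otherwise choose $c$ near $c''$. The space then consists exactly of the vectors that are constant on the level sets of $c$. These level sets are the types. Rule (R2) now gives (a), including the limits $t_j=0$.

For (c), take the closed group generated by $A$ under $\circ$. Its identity component has dense positive points, so it lies in $\mathcal T_E$. Each of its components contains a torsion point, which we take as $\Phi$.

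For (d), part (c) shows that a character trivial on $\mathcal T_E$ takes only roots of unity at the algebraic parameters with support $E$. A regular function on an irreducible variety with this property is constant. ∎

We will often use the following consequence:

> **(2.1)** A symmetric nonnegative member of $\mathcal L$ with constant positive diagonal has an equivalence relation as its support, and equals $c\prod_jK_{t_j}$ there.

Let $\eta\in\mathcal L$ be an equivalence relation, and let $I$ be a union of types of $\mathcal T_\eta$. Write $K_t^I$ for the product with $t_j=t$ on $I$ and $t_j=1$ elsewhere. Then $K_1^I=\eta$, and $\theta=K_0^I$ is a finer equivalence relation. We call $(\theta,\eta)$ an *interval* with layers $I$. The $\theta$-classes in each block of $\eta$ form a cube.

### 2.5 Outline of the Proof

Assume that the problem is not #P-hard. Section 3 shows that $M$ differs from a Hadamard matrix, with repeated rows and columns, only by Ising layers and unary factors.

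Section 4 studies gadgets made from that Hadamard matrix. Every Ising interaction in the clone slides through its crossings. Cabling then shows that no such gadget can itself have a nontrivial Ising layer. It follows that the nonzero entries of every two-terminal gadget have equal modulus. Sweeping a line across the input turns this into smoothness.

Section 5 splits off the Ising layers as tensor factors. Section 6 gives the algorithm.

## 3 Constructing a Hadamard Matrix

Let $\mathcal L$ be tame, let $\Phi\in\mathcal L$ be a $U\times V$ matrix of roots of unity, and let $w\in\mathcal L$ be a positive unary signature on $V$. Put $B=\Phi\operatorname{diag}(w)\Phi^*$.

By (2.1), $|B|=c\prod_jK_{t_j}$ with all $t_j\le1$. Let $I$ be the set of layers with $t_j<1$. Two rows of $\Phi$ are twins exactly when they lie in one block and agree on $I$. Call them *adjacent* if they lie in one block and differ in exactly one layer of $I$. Let $\sigma_1,\sigma_2,\dots$ be the layers of $\mathcal T_{V\times V}$.

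**Lemma 3.1.** *If $x,\tilde x$ are adjacent, their ratio $R=\Phi_x\circ\bar\Phi_{\tilde x}$ is a constant multiple of $\exp(\mathfrak i\gamma\sigma_j)$ for some $j$. Here $0<|\gamma|<\pi/2$ and $\cos\gamma=|B(x,\tilde x)|/c$.*

*Proof.* A 4-cycle with one chord realizes
$$\psi_\varepsilon(y,\tilde y)=\sum_{x,\tilde x}K^I_\varepsilon(x,\tilde x)\,R_{x\tilde x}(y)\,\overline{R_{x\tilde x}(\tilde y)}.$$
For real $\varepsilon$ this matrix is real and symmetric, with constant diagonal. At $\varepsilon=0$ it is a positive constant. By (2.1), for small $\varepsilon>0$ it is a product of Ising matrices in the $\sigma_j$.

Its derivative at $0$ is therefore a combination of $1$ and the $\sigma_j(y)\sigma_j(\tilde y)$. That derivative is also the sum of $RR^*$ over adjacent pairs. Hence each such ratio has the form $R=c_0+\sum_jc_j\sigma_j$.

By Lemma 2.7(b), $B(x,\tilde x)=c_0\,c$, so $c_0\ne0$. Since $|R|=1$, the numbers $c_0,c_1,\dots$ are pairwise orthogonal as vectors in $\mathbb R^2$. As $R$ is not constant, exactly one other $c_j$ is nonzero. ∎

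A matrix of roots of unity is *Hadamard up to twins* if any two rows are twins or orthogonal, the same holds for columns, and the twin classes on each side have equal size.

Now let $\mathcal L$ be generated by a component $M$, and assume it is tame. By Corollary 2.5 and connectivity, $M$ has no zero on $U\times V$. Write $\mathcal T=\mathcal T_{U\times V}$, let $s_1,\dots,s_k$ be its layers, and let $K_t\in\mathcal L$ have parameter $t$ on all of them.

**Lemma 3.2.** *There is $\tilde H\in\mathcal L$, Hadamard up to twins and symmetric if $U=V$, such that $M\in\tilde H\circ\mathcal T$. Twins of $\tilde H$ have the same value of $s$.*

*Proof.* By Lemma 2.7(c), the coset $M\circ\mathcal T$ contains a matrix of roots of unity. Multiply it entrywise by $K_t$, for a root of unity $t$. For all but finitely many $t$, twins of the resulting matrix $\Phi$ have the same $s$. Apply Lemma 3.1 with $w=1$.

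Consider a square $x,x_1,x_{12},x_2$ in the cube of a block of $B$. Let the edges at $x$ have angles $\gamma_1,\gamma_2$. The opposite edges have angles $\pm\gamma_1,\pm\gamma_2$. In each layer $\sigma_j$, the two paths from $x$ to $x_{12}$ have the same total angle modulo $\pi$. Opposite corners are neither twins nor orthogonal.

Suppose the two edges at $x$ use the same layer. Then all four edges use it, since otherwise $\gamma_1=\gamma_2$ and $x_1,x_2$ would be twins. There are three cases for the signs.

- If both signs are plus, the two diagonals give $\cos^2(\gamma_1+\gamma_2)=\cos^2(\gamma_1-\gamma_2)$.
- If the signs differ, then $2\gamma_1\equiv0$ or $2\gamma_2\equiv0\pmod\pi$.
- If both signs are minus, then $2(\gamma_1-\gamma_2)\equiv0\pmod\pi$, so $x_1,x_2$ are twins or orthogonal.

All three are impossible, so the edges at $x$ use different layers. Opposite edges then have the same layer and angle. The only alternative is that each path stays in one layer with total angle zero, which would make $x_{12}$ a twin of $x$.

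Let $\rho_l$ be the layers of $I$ on the block. We have shown that, on the block,
$$\Phi(x,y)=\omega(x)\Psi(y)\prod_l\exp\!\big(\tfrac{\mathfrak i}{2}\gamma_l\,\rho_l(x)\,\sigma_{j(l)}(y)\big),\tag{3.1}$$
where $|\omega|=|\Psi|=1$ and the $j(l)$ are distinct.

Let $P=B^{-1/2}\Phi$ be the polar factor of $\Phi$, with the inverse taken on the range. Different blocks have orthogonal row spaces, and the $\sigma_j$ are uniformly distributed. So $P$ can be computed factor by factor in (3.1). A $2\times2$ factor has eigenvalues $2\cos(\gamma_l/2)$ and $2\mathfrak i\sin(\gamma_l/2)$. Thus $P$ arises from (3.1) by replacing each $\gamma_l$ with $\pm\pi/2$ and rescaling the block.

It follows that rows of $P$ are twins or orthogonal, its twins are those of $\Phi$, and $|P(x,y)|$ depends only on $x$. Since $P=\Phi(\Phi^*\Phi)^{-1/2}$, the same holds for columns. Hence $|P|$ is constant.

Let $\tilde H=P/|P|$. Its entries are roots of unity, because each $e^{2\mathfrak i\gamma_l}$ is. Its twin classes have equal size because $P$ is a partial isometry. It is symmetric when $\Phi$ is. Finally, both $\Phi$ and $P$ belong to the family $S\Phi$, where $S$ ranges over the torus generated by the powers of $B$. Rule (R3) and Lemma 2.7(d) give $\tilde H\in\Phi\circ\mathcal T$. ∎

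## 4 When the Matrix Is Hadamard

In this section $\mathcal L$ is any tame clone that contains a matrix $\tilde H$ that is Hadamard up to twins, and symmetric if $U=V$.

### 4.1 Removing Twins

Write $\tilde H(x,y)=\mu(x)\mu(y)H([x],[y])$, where $\mu$ takes roots of unity as values and $H$ is a Hadamard matrix of order $N$ on the twin classes. The twin relations are in $\mathcal L$, as supports of $\tilde H\tilde H^*$ and $\tilde H^*\tilde H$. The signatures on twin classes whose pullbacks lie in $\mathcal L$ form a tame clone $\mathcal L_H$.

The matrix $H$ itself need not lie in $\mathcal L_H$, so we keep track of $\mu$. A *weight of charge $r$* is a function $\alpha\mapsto\sum_{x\in\alpha}\mu(x)^rw(x)$, where $w\in\mathcal L$ is unary. An *$H$-gadget* is a plane graph with edges labeled $H$ or $\bar H$, in which each inner vertex carries a weight of its own charge. The *charge* of a vertex is its number of $H$-ends minus its number of $\bar H$-ends. Unary members of $\mathcal L_H$, including $1$, are weights of charge zero.

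Replacing $H$ by $\tilde H$ realizes the signature $\rho$ of an $H$-gadget, up to powers of $\mu$ at the terminals. So $\rho\in\mathcal L_H$ if all terminals have charge zero. For at most two terminals, $|\rho|$ and every $\nu(\rho)$ are always in $\mathcal L_H$. These statements remain true if members of $\mathcal L_H$ are added as further constraints.

**Lemma 4.1.** *Every positive unary signature $w\in\mathcal L_H$ is constant.*

*Proof.* Apply Lemma 3.1 to $\tilde H$, or its transpose, and the pullback of $w$. The ratio of two adjacent rows would have a nonzero unweighted mean, although the rows are orthogonal. So no rows are adjacent. Hence $H\operatorname{diag}(w)H^*$ is scalar, and $w$ is constant. ∎

Thus the classes of an equivalence relation $\theta\in\mathcal L_H$ have a common size $|\theta|$. Let $P_\theta=\theta/|\theta|$ be the averaging projection. An interval has the same number of layers in each block, and the unary factors in $\mathcal T_\eta$ are constants.

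Call a matrix supported in $\eta$ a *product* if on each block it is a multiple of $\prod_j\kappa_j(s_j(x),s_j(y))$. Here $\kappa_j=\left[\begin{smallmatrix}\alpha_j&\beta_j\\\beta_j&\alpha_j\end{smallmatrix}\right]$ depends only on the type of $j$. The products form a Zariski closed set.

**Lemma 4.2.** *Let $(\theta,\eta)$ be an interval in $\mathcal L_H$.*

*(a) A polynomial family of members of $\mathcal L_H$, supported in $\eta$ and containing a nonzero multiple of $\eta$, consists of products.*

*(b) Suppose $b\in\mathcal L_H$ is positive semidefinite, supported in $\eta$, nonzero on each block, and $\theta$-invariant in both arguments. Then $b$ is a product.*

*Proof.* Part (a) follows from Lemma 2.7(d) and closedness.

For (b), let $I$ be the layers of the interval and put $b'=b\circ K^I_{1/2}$. The entry sum of $b'$ on each block is positive, since $K^I_{1/2}$ is positive definite on $\theta$-invariant functions. These sums are equal by Lemma 4.1. The family $K^I_\varepsilon b'K^I_\varepsilon$ gives a multiple of $\eta$ at $\varepsilon=1$, and a multiple of $b'$ at $\varepsilon=0$. So $b'$ is a product, and hence so is $b$. ∎

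### 4.2 Transparent Relations

For rows $x,\tilde x$ of $H$, let $R_{x\tilde x}=H_x\circ\bar H_{\tilde x}$. For a symmetric matrix $\varphi$ on the columns define
$$\Theta\varphi(x,\tilde x)=\tfrac1N\,R_{x\tilde x}^*\,\varphi\,R_{x\tilde x}.$$
Define $\Theta$ in the same way for matrices on the rows. This extends the duality map of the Nomura algebra [JMN]. It is realized by a 4-cycle with a chord, so it preserves $\mathcal L_H$. For fixed $x$ the vectors $R_{x\tilde x}$ form an orthogonal basis. Hence every row of $\Theta\varphi$ sums to $\operatorname{tr}\varphi$.

For an equivalence relation $\theta\in\mathcal L_H$, let $\theta^\perp$ consist of the pairs whose ratio is $\theta$-invariant. The matrix $\Theta P_\theta$ has entries in $[0,1]$ and equals $1$ exactly on $\theta^\perp$. By (2.1), $\theta^\perp$ and the support of $\Theta P_\theta$ form an interval.

Row sums give $|\theta||\theta^\perp|\le N$. Call $\theta$ *transparent* if equality holds, that is, if $\Theta P_\theta=\theta^\perp$. The operation $\perp$ reverses inclusions, and $\theta\subseteq\theta^{\perp\perp}$. So if $\theta$ is transparent, then $\theta^\perp$ is transparent and $\theta^{\perp\perp}=\theta$. The full relation is transparent.

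**Lemma 4.3.** *Let $(\theta,\eta)$ be an interval with $k$ layers per block. Then $\theta$ is transparent if and only if $\eta$ is. In that case $(\eta^\perp,\theta^\perp)$ is an interval with $k$ layers per block. If $x,\tilde x$ are at distance $j$ in one of its cubes, then $R_{x\tilde x}$ is $\theta$-invariant and has degree $j$ on every block. All other ratios are orthogonal to the $\theta$-invariant functions.*

*Proof.* Let $\Pi_j$ project onto the $\theta$-invariant functions that have degree $j$ on every block. Put $S_z=\sum_jz^j\Pi_j$. This is a multiple of $K_t^I$ with $t=(1-z)/(1+z)$. Also $S_0=P_\eta$ and $S_1=P_\theta$.

The entries of $\Theta S_z$ are polynomials in $z$ with nonnegative coefficients, and are at most $1$ at $z=1$. For $0<z<1$ the support is fixed, and the entries equal $1$ exactly on $\eta^\perp$. By (2.1), $\Theta S_z=\prod_lK_{\tau_l(z)}$, where each $\tau_l$ is one of these polynomials. Omit the layers with $\tau_l\equiv1$. On each block, row sums give
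$$|\eta^\perp|\prod_l(1+\tau_l(z))=\frac{N}{|\eta|}(1+z)^k.$$
Hence $1+\tau_l=c_l(1+z)^{n_l}$, with $c_l\ge1$ and $c_l2^{n_l}\le2$. So exactly $k$ of the $\tau_l$ equal $z$, and the others are constants in $(0,1)$.

Setting $z=1$ gives $|\theta^\perp|=2^k|\eta^\perp|$. Therefore $|\theta||\theta^\perp|=|\eta||\eta^\perp|$, which proves the first claim. If $\eta$ is transparent, setting $z=0$ shows that there are no constant layers. Each entry of $\Theta S_z$ is then $z^j$ or $0$, which proves the rest. ∎

**Lemma 4.4.** *Every equivalence relation in $\mathcal L_H$ is transparent.*

*Proof.* Let $\theta$ be a maximal counterexample on its sort. Put $\theta_1=\theta^{\perp\perp}$, and let $\eta$ be the support of $\Theta P_{\theta^\perp}$. Then $\theta\subseteq\theta_1\subseteq\eta$, and $(\theta_1,\eta)$ is an interval.

If $\eta=\theta$, then $\theta^\perp$ is transparent, and so is $\theta=\theta_1$. This is a contradiction. Hence $\eta$ is transparent by maximality. By Lemma 4.3 so is $\theta_1$, and therefore so is $\theta^\perp=\theta_1^\perp$.

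Let $\eta'$ be the support of $\Theta P_\theta$. Apply Lemma 4.3 to $(\theta^\perp,\eta')$. It shows that $\eta'$ is transparent and that $(\theta_0,\theta_1)$ is an interval, where $\theta_0=\eta'^\perp$.

Fix $x$. The basis vectors $R_{x\tilde x}$ with $(x,\tilde x)\in\eta'$ are $\theta_0$-invariant, and the others are orthogonal to the range of $P_\theta$. Hence every $\theta$-invariant function is $\theta_0$-invariant, so $\theta_0\subseteq\theta\subseteq\theta_1$.

By Lemma 4.2(b), $P_\theta$ is a product on $\theta_1$. Its nonzero entries are all equal, so each factor is a multiple of $K_0$ or $K_1$. Thus $(\theta,\theta_1)$ is an interval. Lemma 4.3 now makes $\theta$ transparent, a contradiction. ∎

**Corollary 4.5.** *Let $\varphi=K_t^I$ for any interval, and let $F$ be $H$ or $\bar H$. Then*
$$\sum_r\varphi(x,r)\,F(r,y)\,\bar F(r,r')\,F(x,r')=\Theta\varphi(y,r')\,F(x,y).\tag{4.1}$$
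*The same identity holds for $\Theta\varphi$ on the other sort, and $\Theta\Theta\varphi=N\varphi$.*

*Proof.* By Lemmas 4.3 and 4.4, every ratio is an eigenvector of $\varphi$. This is (4.1). Multiply its case $F=H$ by $H(\tilde x,r')\bar H(x,r')\bar H(x,y)$ and sum over $r'$. Orthogonality gives
$$\sum_{r'}\Theta\varphi(y,r')\,H(\tilde x,r')\bar H(x,r')=N\varphi(x,\tilde x)\,H(\tilde x,y)\bar H(x,y).$$
So every ratio on the other sort is an eigenvector of $\Theta\varphi$, with the stated eigenvalue. ∎

### 4.3 Two Hard Signatures of Arity 4

**Lemma 4.6.** *Let $(\theta,\eta)$ be an interval whose layers form a single type $I$, and write $K_t=K_t^I$. Let $\Gamma\in\mathcal T_\eta$ be positive on $\eta$, with parameter $\tau\in(0,1)$ on $I$. No $f\in\mathcal L_H$, with arguments in the cyclic order shown, satisfies either of the following for all $t$:*
$$\sum_rK_t(x,r)\,f(r,x,x',r')=K_t(x',r')\,\Gamma(x,x'),\tag{4.2}$$
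$$\sum_rK_t(x,r)\,f(r,x,r',x')=K_t(x,r')\,\Gamma(x,x').\tag{4.3}$$

*Proof.* Suppose $f$ exists. Average each argument over $\theta$-classes, and join adjacent arguments by $\eta$. We may now regard variables as $\theta$-classes. After scaling $f$, the identity holds with $\Gamma=K_\tau$. In a connected instance all variables lie in one block of $\eta$, which is a cube $\{\pm1\}^k$.

Define a Boolean signature $f_1$ by
$$f_1=K_\tau(x,x')\,[rx=r'x']\ \text{ in case (4.2)},\qquad f_1=K_\tau(x,x')\,[r=r']\ \text{ in case (4.3)}.$$
It satisfies the same identity with one layer. For a connected planar instance made of $f$ and edges $K_t$, let $Z$ be its value on any one block. Let $Z_1$ be the value of the corresponding Boolean instance.

*Claim: $Z=Z_1^k$.* We use induction on the number of copies of $f$. The case of no copies is clear.

Choose a copy, and let $v,w$ be the variables in its slots $r,x$. Inserting an edge $K_0$ makes them distinct. Put a new variable $v'$ in slot $r$, and insert the factor
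$$\prod_{j=1}^kg(v_jw_j,\ v'_jw_j),$$
where $g$ is a $2\times2$ matrix with rows $g_+,g_-$. If $g$ has no zero entry, this factor is a multiple of a planar triangle of Ising edges on $v,v',w$. Denote the two resulting values by $Z(g)$ and $Z_1(g)$. They are forms of degrees $k$ and $1$ in $g$. The original instance corresponds to the identity matrix.

If $g$ has rank one, the edge $vv'$ is absent. Then (4.2) or (4.3) replaces this copy of $f$ by two Ising edges. By induction and continuity, $Z(g)=Z_1(g)^k$ for all $g$ of rank at most one.

Next fix $g$ without zeros, and remove the edge $vw$, leaving $\eta$ in its place. What remains is a binary gadget $b(v,w)$. Let all its edge parameters vary, and insert a further variable edge in series with every argument of every $f$.

When all parameters equal $1$, the gadget is a positive multiple of $\eta$. Indeed, the identity at $t=1$ shows that $f$ has the same positive sum on every block. Lemma 4.2(a) therefore makes $b$ a product. It is $\theta$-invariant and $I$ is one type, so on our block $b=\kappa^{\otimes k}$.

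Restoring the edge $vw$ with a variable parameter shows that $Z(g_+,tg_-)$ is the $k$-th power of a linear polynomial in $t$. Its constant and leading coefficients are values of $Z$ on matrices of rank one. Hence
$$Z(g)=\big(Z_1(g_+,0)+\zeta\,Z_1(0,g_-)\big)^k$$
for some $\zeta$ with $\zeta^k=1$. One $\zeta$ serves for a Zariski dense set of $g$, and so for all $g$. If either linear form vanishes identically, $\zeta$ is irrelevant. Otherwise, comparison on matrices of rank one gives $\zeta=1$. This proves the claim.

Instances made of $f_1$ and $K_\tau$ have nonnegative values in $\mathbb Q(\tau)$. Taking a $k$-th root therefore reduces planar #CSP$(f_1,K_\tau)$ to a finite subset of $\mathcal L_H$.

In case (4.2), an edge $K_{1/\tau}$ between $x$ and $x'$ turns $f_1$ into even parity. In case (4.3), an edge $K_{-\tau}$ in series with $x$ turns it into a multiple of the crossover. So $f_1\notin\widehat{\mathscr M}$, and the Boolean problem is #P-hard by Theorem 2.3. This contradicts tameness. ∎

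### 4.4 Cabling

Call a matrix or vector *flat* if its nonzero entries have equal modulus. We use the medial diagrams familiar from spin models for links [Jo].

**Lemma 4.7.** *If the signature $\rho$ of a two-terminal $H$-gadget is Hermitian with constant positive diagonal, then $\rho$ is flat.*

*Proof.* The matrix $\Gamma_0=\rho\circ\bar\rho$ comes from an $H$-gadget whose terminals have charge zero. Put that gadget in series with its mirror image, obtaining $\Gamma=\Gamma_0\Gamma_0^T$.

Suppose $\rho$ is not flat. By (2.1), $\Gamma_0$ has a type $I$ with parameter $t_0\ne1$. On this type $\Gamma$ has parameter $2t_0/(1+t_0^2)\in(0,1)$. We construct a signature forbidden by Lemma 4.6.

Draw the gadget for $\Gamma$ in a disk, with terminal $x$ at the bottom and $x'$ at the top. Pass to its medial diagram. Each vertex becomes a shaded region, and each edge becomes a crossing where two shaded regions touch. The boundaries of the regions form strands that run straight through crossings. Each terminal region meets the boundary of the disk in an arc, which gives two strand ends.

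Let $L$ be the strand that starts at the left end at $x$. If $L$ reaches the mirror line, then by symmetry it finishes at the left end at $x'$. Otherwise it finishes at the right end at $x$. In both cases the shaded side of $L$ is its right side at the start and at the finish. That side switches at each crossing, so $L$ makes an even number of passages through crossings.

Replace $L$ by three parallel copies numbered $1,2,3$, and give all other strands the number $1$. A crossing on $L$ with label $F$ becomes a grid of three or nine crossings. Label the crossing of strands numbered $i$ and $j$ by $F$ if $i+j$ is even, and by $\bar F$ otherwise. Extend the shading, and let the sorts alternate across the new crossings.

Every old vertex keeps its weight and the labels of its edges. Every new shaded region lies between two consecutive copies. It meets $H$ and $\bar H$ equally often, so it has charge zero, and we give it weight $1$. New regions $r$ and $r'$ meet the boundary at the start and finish of $L$.

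This is an $H$-gadget with four terminals of charge zero, so its signature $f$ is in $\mathcal L_H$. The cyclic order of the terminals is $(r,x,x',r')$ in the first case and $(r,x,r',x')$ in the second.

Attach an edge $\varphi=K_t^I$ between $x$ and $r$, and sum over $r$. Look at the first strand that the cable crosses. From left to right, the regions on its two sides are as follows.

| | left of copy 1 | between 1 and 2 | between 2 and 3 | right of copy 3 |
|---|---|---|---|---|
| after | $y$ | unshaded | $r_1$ | unshaded |
| before | unshaded | $r$ | unshaded | $x$ |

The three crossings are the edges $ry$, $rr_1$ and $xr_1$, labeled $F,\bar F,F$. By (4.1), summing over $r$ replaces these edges and $\varphi$ by an edge $xy$ labeled $F$ and an edge $\Theta\varphi$ between $y$ and $r_1$.

This is the same configuration, mirrored, with the cable shortened by one step. Repeat along $L$. Where $L$ crosses itself, the first passage takes three steps and the second takes one. So the total number of steps is even, say $2m$.

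At the end the original gadget is restored. The moving edge has become $N^mK_t^I$, and it joins $r'$ to the terminal at which $L$ finishes. Thus $N^{-m}f$ satisfies (4.2) or (4.3), a contradiction. ∎

**Lemma 4.8.** *(a) Every nonnegative unary $w\in\mathcal L_H$ is flat. (b) The signature $\rho$ of every two-terminal $H$-gadget is flat.*

*Proof.* (a) Assume $w\ne0$. By Lemma 4.7, $H\operatorname{diag}(w)H^*$ is flat. It is positive semidefinite, and its support is an equivalence relation with classes of equal size. So its blocks have rank one and equal traces. Its nonzero eigenvalues are therefore equal. These eigenvalues are the nonzero numbers $Nw(y)$.

(b) Assume $\rho\ne0$, and put $\Gamma_0=\rho\circ\bar\rho$ and $\Gamma=\Gamma_0\Gamma_0^T$. By (a), the nonzero rows of $\Gamma$ have a common sum $\xi$. This is the largest eigenvalue of $\Gamma$. Let $m$ be the number of nonzero rows.

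The nonnegative matrix $\Theta(\Gamma^n)$ comes from an $H$-gadget. It has diagonal $m\xi^n/N$ and row sums $\operatorname{tr}\Gamma^n$. It is flat by Lemma 4.7, so $N\operatorname{tr}\Gamma^n/(m\xi^n)$ is a positive integer for every $n\geq 1$. An eigenvalue in $(0,\xi)$ would make this sequence strictly decreasing.

Hence all nonzero singular values of $\Gamma_0$ are equal. By the Perron–Frobenius theorem, each block of $\Gamma_0$ has rank one. Applying (a) to its row and column sums shows that each block is constant. Applying (a) to the row sums of both $\Gamma_0$ and $\Gamma_0\circ\Gamma_0$ shows that these constants agree. ∎

### 4.5 The Values Are Smooth

**Theorem 4.9.** *For each sort and each $d\ge1$, let $O_d$ be a weight of charge $d$. Assume that all entries lie in one number field, and that the first nonzero entry of each $O_d$ is $1$. Then every entry is zero or a root of unity, and the planar values of $Z_{\rm core}$ form a smooth set.*

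*Proof.* Join a vertex with weight $O_d$ to a terminal by $d$ paths labeled $H,\bar H$. This $H$-gadget has signature $N^dO_d$. By Lemma 4.8(a), every $\nu(O_d)$ is flat. So the nonzero entries of $O_d$ are roots of unity, and finitely many $O_d$ occur. All signatures below have entries in one cyclotomic field $\mathbb Q(\zeta)$.

Let $Z=Z_{\rm core}(G)\ne0$. Draw the medial diagram of $G$ so that each crossing has its two shaded regions on its left and right. Move a horizontal line upward, meeting one event at a time. The line meets the shaded regions in segments.

Let $\psi$ be the signature of the part below the line, with one variable per segment. A vertex receives its weight only when its whole region has passed below the line. The quantity $\|\psi\|^2$ starts at $1$, ends at $Z\bar Z$, and is never zero. We show that each event multiplies it by a number from a fixed finite set.

The birth of a segment multiplies it by $N$. The splitting of a segment and the passage of a crossing leave it unchanged.

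For the other two events, glue the lower part to its complex conjugate mirror image along the line. Every region that crosses the line then has charge zero, and the mirror images of weights have the correct charges. So the following matrices $\rho$ come from $H$-gadgets, and are flat by Lemma 4.8(b).

*Two adjacent segments merge.* Make their variables the terminals. Then $\rho$ is nonnegative, and the factor is $\operatorname{tr}\rho/\sum_{x,y}\rho(x,y)$. By flatness it has finitely many possible values.

*A segment dies.* Cut the glued picture along that segment, and make its two sides the terminals. Then $\rho$ is positive semidefinite, and the factor is
$$\frac1{\operatorname{tr}\rho}\sum_{x,y}O(x)\,\rho(x,y)\,\bar O(y).$$
Here $O$ is the weight of the vertex if its region ends at this event, and $O=1$ otherwise.

By flatness, $\rho(x,y)=c\,u(x)/u(y)$ on each block, where we normalize one value of $u$ per block to be $1$. Lemma 4.8(a), applied to the row sums of $\nu(\rho)$, shows that $\nu(u)$ is constant on each block for every $\nu$. So the values of $u$ are roots of unity in $\mathbb Q(\zeta)$. Hence $\rho/\operatorname{tr}\rho$ lies in a finite set, and so does the factor.

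It follows that $Z\bar Z$ is a unit outside a fixed finite set $S$ of primes of $\mathbb Q(\zeta)$. Both $Z$ and $\bar Z$ are algebraic integers, so $Z$ is an $S$-unit. The group of $S$-units is finitely generated. ∎

## 5 When There Are Ising Layers

Return to a component $M$ that generates a tame clone $\mathcal L$. Let $s$, $K_t$ and $\tilde H$ be as in Lemma 3.2. The layers $s_j$ descend to twin classes, and we work in $\mathcal L_H$.

On either sort, the relation $\theta_s$ of having equal $s$ forms an interval with the full relation, and its layers are the $s_j$. To see this, apply (2.1) to $K_{1/2}K_{1/2}^T$ or $K_{1/2}^TK_{1/2}$, and compare centered logarithms. Each layer that occurs is a $\pm1$-valued linear form in $s$, hence a coordinate up to sign.

Call the classes of $\theta_s^\perp$ *sheets*. By Lemma 4.3, a sheet is a cube with $2^k$ points. Two of its points at distance $j$ have a ratio that is a function of $s$ of degree $j$. Rows in different sheets are orthogonal on every fiber of $s$. The same statements hold for columns.

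**Lemma 5.1.** *Let $x,\tilde x$ be neighbors in a sheet. Either $s(x)=s(\tilde x)$, or they differ in exactly one coordinate $j$ and $R_{x\tilde x}$ is a multiple of $s_j$.*

*Proof.* Let $B_\varepsilon$ be the Gram matrix of the rows of $H(x,y)\prod_j(1+\varepsilon s_j(x)s_j(y))$. Then $|B_\varepsilon|\in\mathcal L_H$, and it vanishes between different sheets. Within a sheet, put $\sigma=s(x)$ and $\tilde\sigma=s(\tilde x)$. Let $\hat R$ denote the Fourier coefficients of $R_{x\tilde x}$. We have
$$B_\varepsilon(x,\tilde x)=N\sum_{J\subseteq[k]}\hat R(J)\prod_{j\in J}(\varepsilon\sigma_j+\bar\varepsilon\tilde\sigma_j)\prod_{j\notin J}(1+|\varepsilon|^2\sigma_j\tilde\sigma_j).$$

For neighbors, the coefficient of $\varepsilon$ is $N$ times a value of $R_{x\tilde x}$, so it is nonzero. Thus for generic $\varepsilon$ the blocks of $|B_\varepsilon|$ are the sheets. Normalize the diagonal to $1$. By (2.1), the entry from $x$ to its antipode is the product of the entries from $x$ to its $k$ neighbors. By continuity this holds for all $\varepsilon$.

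Take $\varepsilon=e^{\mathfrak i\gamma}$ with $0<\gamma<\pi/2$. The antipodal ratio is a multiple of $s_1\cdots s_k$, so the antipodal entry is $\cos^{k-p}\gamma\,\sin^p\gamma$ for some $p$. The entry at a neighbor is

- $\cos\gamma$, if $\sigma=\tilde\sigma$;
- $|\hat R(\{j\})|\sin\gamma$, if they differ exactly in coordinate $j$;
- $0$, otherwise.

So the last case never occurs, and $|\hat R(\{j\})|=1$ in the second. ∎

**Lemma 5.2.** *The map $s$ is a bijection from each sheet to $\{\pm1\}^k$.*

*Proof.* We treat rows. Let $D$ be the sheet relation. By Lemma 4.2(b), $P_{\theta_s}DP_{\theta_s}$ is a product. Let $I$ be the set of layers whose factor is diagonal. It is a union of types.

If $I$ is empty, the nonnegative matrix $DP_{\theta_s}$ has connected support. By Corollary 2.5 it has no zero entry. So each sheet meets every fiber, which proves the lemma.

Suppose $I\ne\emptyset$. Then $s_I=(s_j)_{j\in I}$ is constant on row sheets. The ratios from a row $x$ to its neighbors form an orthogonal basis of the linear forms in $s$. By Lemma 5.1, those that change $s(x)$ are multiples of coordinates outside $I$. The remaining ratios therefore span all $s_j$ with $j\in I$.

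Each remaining ratio is between two rows with equal $s$. Such a ratio is constant on column sheets, because the ratio of two columns in one sheet depends only on $s$. Hence $s_I$ is constant on column sheets too.

The matrices $K_t^I$ are available between any two sorts, by composition with $K_0$. Take a 4-cycle labeled alternately $H$ and $\bar H$, and attach a terminal to each vertex by $K_0^I$. Its signature depends only on the values of $s_I$ at the terminals.

By orthogonality on fibers, the signature vanishes unless opposite terminals agree. When they agree it is a positive sum of squared moduli, and is a function of two adjacent terminals. Summing out the other two terminals realizes that function, so we can divide by it.

The result is a crossover for variables in $\{\pm1\}^I$. With it, the partition function of $K_{1/2}^{\otimes|I|}$ on arbitrary graphs reduces to planar instances. That problem is #P-hard, since the matrix is positive and has rank greater than one [BG]. This contradicts tameness. ∎

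Put $\tilde H'=\tilde H\circ K_{-\mathfrak i}$. By Lemmas 5.1 and 5.2, neighbors in a sheet differ in one coordinate $j$ and have ratio proportional to $s_j$. The corresponding rows of $K_{-\mathfrak i}$ also have ratio proportional to $s_j$. So all rows of a sheet become twins in $\tilde H'$, while different sheets remain orthogonal. The same holds for columns.

Thus $\tilde H'$ is Hadamard up to twins. Write
$$\tilde H'(x,y)=\mu'(x)\mu'(y)H'(a(x),a(y)),$$
where $a(x)$ is the sheet of $x$. The twin classes of $\tilde H$ are exactly the pairs $(s,a)$.

Since $M\in\tilde H'\circ\mathcal T$, Lemma 2.7(a) gives **(F1)** with Hadamard matrix $H'$ and $\lambda=\mu'u$, where $u\in\mathcal L$ on each sort. If $U=V$, symmetry makes the row and column factors proportional, so one function $u$ serves for both.

**Lemma 5.3.** *Fix a sort and $d\ge1$. Let $W(\sigma,\alpha)$ be the sum of $\lambda(x)^d$ over the colors with $s(x)=\sigma$ and $a(x)=\alpha$. If $W\ne0$, then $W(\sigma,\alpha)=\chi(\sigma)O(\alpha)$ for a character $\chi$, and the matrix $\chi(s(x))\chi(s(y))$ is in $\mathcal L$.*

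*Proof.* Take the $d$-th entrywise power of the Gram matrix of $\tilde H'$ on this sort. Multiply its ends by $u^d$ and $\bar u^d$, and sum over the twin classes of $\tilde H$. This shows that
$$b=[\alpha=\tilde\alpha]\,W(\sigma,\alpha)\,\overline{W(\tilde\sigma,\alpha)}$$
is in $\mathcal L_H$.

Let $S_z$ multiply the degree-$j$ part in $\sigma$ by $z^j$, keeping $\alpha$ fixed. For $z\ne-1$ it is a multiple of an Ising matrix restricted to sheets, so it is in $\mathcal L_H$. The diagonal of $S_zbS_z^*$ is $|S_zW|^2$, which is flat by Lemma 4.8(a).

The coordinates of $S_zW$ are polynomials in $z$. Any two that are not identically zero have equal modulus at generic complex $z$, so they are proportional. Hence the homogeneous parts of $W$ are all multiples of one vector. They are mutually orthogonal, so $W$ has a single degree $j$.

Summing $b$ over $\alpha$ and $\tilde\alpha$ gives $\sum_\alpha W(\sigma,\alpha)\overline{W(\tilde\sigma,\alpha)}$. By Lemma 4.2(b) this matrix is a product. Its range contains only functions of degree $j$, so every factor has rank one. Its range is therefore spanned by one character $\chi$, and both claims follow. ∎

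**Theorem 5.4.** *If Pl-GH$(M)$ is not #P-hard, then every component of $M$ has smooth Ising form.*

*Proof.* We have proved (F1). Let $\mathcal L^+$ be generated by the component and the finitely many unary characters $\chi(s(x))$ from Lemma 5.3.

This clone is tame. Indeed, $\chi(s(x))\chi(s(y))$ is in $\mathcal L$ between any two sorts, by composition with $K_0$. In a connected instance, placing this matrix along a path moves an occurrence of $\chi$ to a chosen root. Lemma 2.6 then evaluates the instance.

In the notation of Lemma 5.3,
$$2^kO(\alpha)=\sum_{x:\,a(x)=\alpha}\mu'(x)^d\,u(x)^d\chi(s(x)).$$
So $O$ is a weight of charge $d$ for $\tilde H'$ in $\mathcal L^+$. Its entries lie in the field generated by the values of $\lambda$. Normalize these weights, and take $O_d=0$ when $W=0$. Theorem 4.9, applied to $\mathcal L^+$ and $\tilde H'$, gives (F2) and (F3). ∎

## 6 Main Theorem

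**Lemma 6.1.** *A core that satisfies (F2) and (F3) is computable in $\mathrm{FP}^{\mathrm{LWPP}}$.*

*Proof.* Its value $Z$ is a sum of roots of unity in a fixed ring $\mathbb Z[\zeta]$. Each coordinate $z$ of $Z$ in an integral basis is therefore a GapP function of the sorted graph.

By (F3), the nonzero values are $S$-units for a fixed finite set $S$ of primes. On inputs of size at most $n$, all conjugates of $Z$ have modulus at most $N^n$. Since $Z$ is integral, the product formula bounds the logarithm of every absolute value of a nonzero $Z$ by $O(n)$ in modulus.

By the $S$-unit theorem, the exponents of $Z$ in fixed generators are $O(n)$. We can thus compute, in time polynomial in $n$, a list $T_n$ of integers that contains every possible value of every coordinate.

Let $h(1^n)$ be the product of $c-c'$ over ordered pairs of distinct members of $T_n$. Consider a query of length $n$ asking whether $z=c$. For $c\in T_n$, the function
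$$h(1^n)\prod_{c'\in T_n\setminus\{c\}}\frac{z-c'}{c-c'}$$
is a polynomial-time integer multiple of a product of GapP functions. It equals $h(1^n)$ if $z=c$, and zero otherwise. On all other queries use the value zero. The query language is in LWPP, and polynomially many queries determine $Z$. ∎

**Theorem 6.2.** *Let $M$ be a symmetric matrix of algebraic complex numbers. Then Pl-GH$(M)$ is #P-hard unless every component of $M$ has smooth Ising form, in which case it is in $\mathrm{FP}^{\mathrm{LWPP}}$.*

*Proof.* The hardness statement is Theorem 5.4.

For the algorithm, it suffices to treat a connected graph with an edge, one component of $M$, and one sorting. The data $c_d,\chi_d,O_d$ are computed directly from (F2). The contribution to $Z_M(G)$ is
$$\Big(\prod_vc_{\deg v}\Big)\cdot\prod_{j=1}^k\Big(\sum_{\sigma\in\{\pm1\}^{V(G)}}\ \prod_{uv}K_{t_j}(\sigma_u,\sigma_v)\prod_{v\in X_j}\sigma_v\Big)\cdot Z_{\rm core}(G),$$
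where $X_j$ is the set of vertices $v$ for which $\chi_{\deg v}$ contains coordinate $j$.

Each middle factor is a planar Boolean instance over $\{K_{t_j},[1,-1]\}\subseteq\widehat{\mathscr M}$. The FKT algorithm computes it. Lemma 6.1 computes the last factor. ∎

If a problem in $\mathrm{FP}^{\mathrm{LWPP}}$ is #P-hard, then $\mathrm{PP}^{\mathrm{PP}}\subseteq\mathrm{PP}^{\mathrm{LWPP}}=\mathrm{PP}$. This completes the proof of Theorem 1.1.
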